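\documentclass{article}

\usepackage{amsmath,amssymb,hyperref}
\usepackage[a4paper,left=2.8cm,right=2.8cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newenvironment{proof}{{\noindent\it Proof.}\quad}{\hfill $\square$\\}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}

\begin{document}

\title{The sharp order in the Erd\H{o}s--Fuchs theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Erd\H{o}s--Fuchs theorem limits how evenly the sums of two elements of a
set of positive integers can be distributed: the number of pairs with sum at
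most $N$ cannot be $cN+o(N^{1/4})$ with $c>0$. We show that the error
$O(N^{1/4})$ is attained, which removes the logarithm from Ruzsa's bound of
1997. More generally, for every $k\geq2$, the least possible order of the
error for $k$ summands is exactly $N^{(1-1/k)^2}$. For $k\geq3$, a
maximal-function argument raises the known lower exponent $1/4$ to this value,
and independent equal-weight cubature rules attain it. In the critical case
$k=2$, we prove a completion theorem in which correlations inside a new sparse
block of points cancel the large errors left by the earlier points.
\end{abstract}

\section{Introduction}

The Gauss circle problem asks how regularly the sums of two squares are
distributed. Erd\H{o}s and Fuchs \cite{EF} discovered that an irregularity of
size about $N^{1/4}$ is present for every sequence whose pairwise sums have a
positive mean density. In this paper, we determine the exact order of the
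unavoidable irregularity, for two summands and for any larger number.

\subsection{The Erd\H{o}s--Fuchs theorem and its converse}

For a nondecreasing unbounded sequence $A=(a_n)_{n\geq1}$ of nonnegative real
numbers and an integer $k\geq2$, let
\[
 R_k(A;x):=\#\{(n_1,\ldots,n_k):a_{n_1}+\cdots+a_{n_k}\leq x\}.
\]
An infinite set of positive integers is identified with its increasing
enumeration. Erd\H{o}s and Fuchs proved that no integer sequence satisfies
$R_2(A;N)=cN+o(N^{1/4}(\log N)^{-1/2})$ with $c>0$. Jurkat (unpublished) and
Montgomery and Vaughan \cite{MV} removed the logarithm and showed that
\begin{equation}\label{eq:MV}
 R_2(A;N)=cN+o(N^{1/4})
\end{equation}
is impossible. The squares do not show that this is sharp, because the error
in the circle problem is $\Omega((N\log N)^{1/4})$ by a theorem of Hardy
\cite{Hardy}. By choosing one random point in each of a sequence of
consecutive intervals, Ruzsa \cite{Ruzsa} obtained a sequence with
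\begin{equation}\label{eq:Ruzsa}
 R_2(A;N)=cN+O(N^{1/4}\log N).
\end{equation}
To our knowledge, the gap between \eqref{eq:MV} and \eqref{eq:Ruzsa} has
remained open.

For $k\geq3$, the gap is a power of $N$. Vaughan \cite{Vaughan} extended the
theorem of Erd\H{o}s and Fuchs to $k$ summands, and the error $o(N^{1/4})$ was
excluded for every $k$ by Tang \cite{Tang}; see also Chen and Tang
\cite{ChenTang}. We know of no earlier lower bound with an exponent above
$1/4$. In the other direction, Dai and Pan \cite{DaiPan} extended Ruzsa's
construction to $k$ summands, with an exponent that tends to $1$ as $k$ grows
and is larger than the one obtained below.

\subsection{Why completion?}

A random construction has errors of the correct typical size, but among the
many values of $N$ a few errors are much larger. We correct these afterwards
by adding more points.

The model is the completion method of Wu and Zhuang \cite{WZ} for nested QMC
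designs on spheres. They keep the inherited nodes, extract the low-frequency
part of their discrepancy, and subtract it from a constant density. The new
block is an equal-weight cubature rule for the corrected density, and the step
is then iterated. We follow this scheme, although no theorem of \cite{WZ} is
needed.

The difference is that $R_2$ is quadratic in the counting measure, so a
correction also interacts with itself. We use this interaction to perform the
cancellation. The correction is built from a Gaussian process with covariance
\[
 \Gamma(s-s')+K(s+s'),\qquad \widehat\Gamma=|\widehat K|.
\]
The function $K$ prescribes the mean of its convolution square. The size of
the fluctuations is governed by $L^2$ norms of $K$ and its derivatives, no
matter how concentrated $K$ is. An error that is small in mean square is
thereby exchanged for a random error with rapidly decaying tails.

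The ensuing iteration, which truncates a random error and randomizes the
excess again, is that of de Leeuw, Kahane, and Katznelson \cite{LKK}. The use
of successively smaller groups of variables to repair successively fewer
constraints also occurs in the work of Kim and Roche \cite{KR}.

\subsection{Sets with optimal error}

Put
\[
 \theta_k:=\Bigl(1-\frac1k\Bigr)^2,
\]
so that $\theta_2=1/4$, $\theta_3=4/9$, and $\theta_4=9/16$. Our results are
as follows.

\begin{theorem}[Sharp Erd\H{o}s--Fuchs theorem]\label{thm:main}
 Let $k\geq2$ and $c>0$.
 \begin{enumerate}
  \item[(i)] No nondecreasing unbounded sequence $A$ of nonnegative real
  numbers satisfies
  \[
   R_k(A;N)=cN+o(N^{\theta_k}).
  \]
  \item[(ii)] There is a set $A$ of positive integers such that
  \[
   R_k(A;N)=cN+O(N^{\theta_k}).
  \]
 \end{enumerate}
\end{theorem}

Part (i) is proved in Section~\ref{sec:lower}. For $k=2$, it is the known
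bound \eqref{eq:MV}. Part (ii) is proved in Section~\ref{sec:higher} for
$k\geq3$ and in Section~\ref{sec:critical} for $k=2$. The exponent $\theta_k$
is also the one produced by the flat boundary points of
$|x_1|^k+\cdots+|x_k|^k\leq N$ in lattice point counting; compare Randol
\cite{Randol}.

\subsection{Notations}

We write $X\lesssim Y$ if $|X|\leq CY$, and $X\asymp Y$ if
$X\lesssim Y\lesssim X$. Constants may depend on $k$ and on the orders of the
moments and derivatives involved. Densities are identified with the
corresponding measures, $|\xi|$ is the total variation measure of $\xi$, and
$D$ is the distributional derivative. We put
$\widehat f(\omega)=\int f(x)e^{-\mathrm i\omega x}\dd x$ and
$\norm f_{H^r}^2=\sum_{a\leq r}\norm{D^af}_2^2$, and interpret $y_+^0$ as the
indicator of $y\geq0$. For a random variable $X$, let
$\norm X_{(p)}=(\E|X|^p)^{1/p}$.

We use four standard inequalities, where $2\leq p<\infty$.
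\begin{enumerate}
 \item[(P1)] If $X_l$ are independent and centered, with $|X_l|\lesssim1$,
 then $\norm{\sum X_l}_{(p)}\lesssim1+(\sum\E|X_l|)^{1/2}$. This follows from
 Rosenthal's inequality; see \cite{Burkholder}.
 \item[(P2)] Martingale differences satisfy
 $\norm{\sum X_l}_{(p)}^2\lesssim\sum\norm{X_l}_{(p)}^2$, by the inequalities
 of Burkholder \cite{Burkholder} and Minkowski.
 \item[(P3)] If $X$ is an $L^2$ limit of polynomials of degree at most two in
 jointly Gaussian variables, then $\norm X_{(p)}\lesssim\norm X_{(2)}$; see
 \cite{Janson}.
 \item[(P4)] If $g$ is a standard Gaussian vector and $F$ is a $C^1$ function
 whose gradient has polynomial growth, then
 $\E|F(g)-\E F(g)|^4\lesssim\E|\nabla F(g)|^4$, uniformly in the dimension.
 This is the Maurey--Pisier inequality \cite{Pisier}.
\end{enumerate}

\section{The lower bound}\label{sec:lower}

An estimate for $R_k$ controls the $k$th power of the generating function of
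$A$. A maximal function allows us to extract the $k$th root on the correct
branch. The resulting approximation is then too accurate for a sum of unit
point masses.

\begin{theorem}[Lower bound]\label{thm:lower}
 Part \textup{(i)} of Theorem~\ref{thm:main} holds for every $k\geq2$.
\end{theorem}

\begin{proof}
 Suppose otherwise, and write $b=1-1/k$ and $\theta=b^2$. By monotonicity and
 scaling, we may assume that $E(x):=R_k(A;x)-x=o(x^\theta)$ for real
 $x\to\infty$. For $\operatorname{Re}z>0$, let
 \[
  f(z):=\sum_ne^{-a_nz},\qquad
  \mathcal E(z):=\int_0^\infty E(x)e^{-xz}\dd x,\qquad
  F(z):=z^{1/k}f(z).
 \]
 Then $F(z)^k=1+z^2\mathcal E(z)$. In the sector
 $|\operatorname{Im}z|\leq\operatorname{Re}z$, we have
 $z^2\mathcal E(z)\lesssim|z|^{1-\theta}$ as $z\to0$. Since $F$ is positive on
 the real axis, it equals the principal root $(1+z^2\mathcal E(z))^{1/k}$ in
 the part of this sector near $0$.

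 Fix $Q\geq1$, let $N\to\infty$, and put $T=QN^{-b}$ and
 $\mathcal E^*(y)=\sup_{\sigma\geq1/N}|\mathcal E(\sigma+\mathrm iy)|$. To the
 right of the line $\operatorname{Re}z=1/N$, the function $\mathcal E$ is the
 Poisson integral of its values on that line. The Hardy--Littlewood maximal
 theorem and Plancherel's theorem give
 \begin{equation}\label{eq:maximal}
  \int_\R\mathcal E^*(y)^2\dd y
  \lesssim\int_0^\infty E(x)^2e^{-2x/N}\dd x=o(N^{1+2\theta}).
 \end{equation}

 Let $z=1/N+\mathrm iy$ with $|y|\leq T$, and set
 $\eta=2|z|^2\mathcal E^*(y)$. The horizontal segment from $z$ to
 $\max\{1/N,|y|\}+\mathrm iy$ ends in the sector, and $|F^k-1|\leq\eta$ on it.
 If $\eta\leq1/2$, then by continuity $F$ is the principal root on the whole
 segment, so $|F(z)-1|\lesssim\eta$. If $\eta>1/2$, then
 $|F(z)-1|\leq2+\eta\leq5\eta$. In both cases,
 \begin{equation}\label{eq:root}
  |f(z)-z^{-1/k}|\lesssim|z|^{2-1/k}\mathcal E^*(y)
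  \lesssim T^{1+b}\mathcal E^*(y).
 \end{equation}

 The function $\Phi(x)=(2\sin(x/2)/x)^2$ has a bounded Fourier transform
 supported in $[-1,1]$. Define
 \[
  g_1(x):=\sum_ne^{-a_n/N}\Phi(T(x-a_n)),\qquad
  g_2(x):=\int_0^\infty e^{-s/N}\Phi(T(x-s))\frac{s^{-b}}{\Gamma(1/k)}\dd s.
 \]
 By Plancherel's theorem, \eqref{eq:maximal}, and \eqref{eq:root},
 \begin{equation}\label{eq:close}
  \norm{g_1-g_2}_2^2=o(T^{2b}N^{1+2\theta})=o(N).
 \end{equation}

 Let $J=[N/2,3kN]$. Splitting the integral at $s=N/4$ gives
 \[
  g_2(x)\lesssim N^{-b}T^{-1}+N^{1/k}(TN)^{-2}\lesssim Q^{-1},\qquad x\in J,
 \]
 so $\norm{g_2}_{L^2(J)}^2\lesssim N/Q^2$. The number of terms $a_n\leq x$
 lies between $R_k(A;x)^{1/k}$ and $R_k(A;kx)^{1/k}$. Hence $(N,2kN]$ contains
 $\gtrsim N^{1/k}$ terms. Keeping only the corresponding diagonal terms in
 $g_1^2$, we obtain $\norm{g_1}_{L^2(J)}^2\gtrsim N^{1/k}/T=N/Q$. The constants
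 in these two bounds do not depend on $Q$. For large $Q$, they contradict
 \eqref{eq:close}.
\end{proof}

\section{The range $k\geq3$}\label{sec:higher}

The $k$th convolution power of the density $x^{1/k-1}$ is constant. We
discretize this density by independent random rules that are exact for affine
functions. Exactness controls the part of the error that is linear in the
discrepancy, and independence controls the rest. The three lemmas of this
section will also be used for $k=2$.

The first lemma is an instance of \emph{complete mixability}, which is known
for densities bounded below \cite{PWW}. We give a direct construction.

\begin{lemma}[Unbiased equal-weight cubature]\label{lem:cubature}
 Let $\rho$ be a density on a compact interval $I$, with $\int_I\rho=7$ and
 $\rho\geq6/|I|$. There are random points $X_1,\ldots,X_7\in I$ such that
 \[
  \xi:=\sum_{l=1}^7\delta_{X_l}-\rho
 \]
 always annihilates affine functions, and $\E\xi=0$. In particular,
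 $\E|\xi|\leq2\rho$.
\end{lemma}

\begin{proof}
 We may take $I=[0,1]$. Let $X_1$ have density $\rho-6$ and mean $\mu$. Let
 $X_2$ be uniform and independent of $X_1$, and let $X_3$ be the fractional
 part of $\mu-X_1-X_2$, which is also uniform. Then
 $W=X_1-\mu+X_2+X_3-1$ is an integer with $|W|<2$ and $\E W=0$.

 Take an independent variable $U$, uniform on $[0,1/2]$. The last four points
 consist of $1+W$ copies of the pair $(U,\frac12-U)$ and $1-W$ copies of the
 pair $(\frac12+U,1-U)$. Their sum is $2-W$, and their expected counting
 measure has constant density $4$. Thus the seven points have expected density
 $\rho$, and their sum is $\mu+3=\int x\rho(x)\dd x$.
\end{proof}

Suppose that a measure $\xi$ of total variation $O(1)$ is supported in an
interval of length $O(\ell)$ containing $s_0$, and annihilates the polynomials
of degree less than $q$, where $q\geq1$. For $0\leq\gamma<1$,
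\begin{equation}\label{eq:taylor}
 \int(x-s)_+^\gamma\dd\xi(s)
 \lesssim\ell^\gamma\Bigl(1+\frac{|x-s_0|}\ell\Bigr)^{\gamma-q}.
\end{equation}
This is immediate if $|x-s_0|\lesssim\ell$, and otherwise follows from
Taylor's formula.

\begin{lemma}[The linear term]\label{lem:linear}
 Let $k\geq2$. Let $I_\alpha\subset[0,\infty)$ be intervals with bounded
 overlap such that $|I_\alpha|\asymp(1+s)^{1-1/k}$ for $s\in I_\alpha$. Suppose
 that each $\xi_\alpha$ is supported in $I_\alpha$, has total variation
 $O(1)$, and annihilates affine functions. Then
 \[
  \sum_\alpha\int(x-s)_+^{1-1/k}\dd\xi_\alpha(s)\lesssim x^{\theta_k},
  \qquad x\geq1.
 \]
\end{lemma}

\begin{proof}
 Apply \eqref{eq:taylor} with $\gamma=1-1/k$, $q=2$, and $\ell=x^\gamma$, and
 put $M=x^{1/k}$. There are $O(M)$ intervals meeting $[0,x/2]$, and each
 contributes $O(\ell^\gamma M^{\gamma-2})$. Among the other intervals meeting
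 $[0,x]$, only $O(1)$ lie at distance between $l\ell$ and $(l+1)\ell$ from $x$,
 for each $l\geq0$. Since $\gamma-2<-1$, the total is
 $O(\ell^\gamma)=O(x^{\theta_k})$.
\end{proof}

\begin{lemma}[Passage to distinct integers]\label{lem:integers}
 Let $k\geq2$. Suppose that a nondecreasing sequence $B=(b_n)$ of nonnegative
 real numbers satisfies
 \[
  \#\{n:b_n\leq x\}=Cx^{1/k}+O(1),\qquad R_k(B;x)=c_0x+O(x^{\theta_k}),
 \]
 where $C,c_0>0$. Then part \textup{(ii)} of Theorem~\ref{thm:main} holds for
 this $k$ and every $c>0$.
\end{lemma}

\begin{proof}
 After scaling, $c_0=c$. Put $a_0=b_0=0$ and
 $a_n=\max\{a_{n-1}+1,\lceil b_n\rceil\}$. For $l\leq n$, we have
 $n-l\leq C(b_n-b_l)^{1/k}+O(1)\leq b_n-b_l+O(1)$. Therefore
 \[
  b_n\leq a_n=\max_{0\leq l\leq n}(\lceil b_l\rceil+n-l)\leq b_n+O(1).
 \]
 The $a_n$, $n\geq1$, are distinct positive integers, and
 $R_k(B;x-O(1))\leq R_k(A;x)\leq R_k(B;x)$.
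\end{proof}

\begin{theorem}[Optimal sets for $k\geq3$]\label{thm:higher}
 Part \textup{(ii)} of Theorem~\ref{thm:main} holds for every $k\geq3$.
\end{theorem}

\begin{proof}
 Let $\lambda(x)=(7/k)x^{1/k-1}$ on $(0,\infty)$. Each interval
 $I_n=[n^k,(n+1)^k]$, $n\geq0$, has mass $7$. For $n\geq n_0(k)$, apply
 Lemma~\ref{lem:cubature} to $\lambda|_{I_n}$, independently for different $n$.
 For $n<n_0$, put seven points at the barycenter of $\lambda|_{I_n}$. Let
 $\xi_n$ be the discrepancy measures and $B$ the resulting sequence. Its
 counting function is $7x^{1/k}+O(1)$.

 For $0\leq l\leq k$, we have $\lambda^{*l}((-\infty,x])=c_lx_+^{l/k}$ with
 $c_l>0$. Put $M=x^{1/k}$ and $\ell=x^{1-1/k}$. The binomial theorem gives
 \[
  R_k(B;x)=c_kx+\sum_{r=1}^k\binom krc_{k-r}S_r(x),
 \]
 where
 \[
  S_r(x):=\sum_{0\leq n_1,\ldots,n_r\leq M}
  \int(x-s)_+^{1-r/k}\dd(\xi_{n_1}*\cdots*\xi_{n_r})(s).
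 \]
 Lemma~\ref{lem:linear} gives $S_1(x)\lesssim x^{\theta_k}$. Let $r\geq2$ and
 $\gamma=1-r/k$. Each convolution above annihilates cubic polynomials, so by
 \eqref{eq:taylor} the corresponding term is bounded by a constant times
 \[
  \beta(\mathbf n):=\ell^\gamma
  \Bigl(1+\frac{|x-n_1^k-\cdots-n_r^k|}\ell\Bigr)^{-3}.
 \]

 Divide the tuples into $O(1)$ classes by fixing the positions and values of
 the entries below $n_0$, and the pattern of equalities among the other
 entries. Suppose that, in a given class, $d_1$ of the free indices occur once
 and $d_2$ occur more than once. Then $d_1+2d_2\leq r$, and for large $x$,
 \begin{equation}\label{eq:beta}
  \sum_{\mathbf n\text{ in the class}}\beta(\mathbf n)^2
  \lesssim\ell^{2\gamma}M^{d_1+d_2-1}.
 \end{equation}
 Indeed, the tuples with $\sum n_a^k\leq x/2$ contribute
 $O(\ell^{2\gamma}M^{d_1+d_2-6})$. In any other tuple, the largest index is
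 $\gtrsim M$, and a unit change in it moves $\sum n_a^k$ by $\gtrsim\ell$.
 Summing over that index first proves \eqref{eq:beta}.

 Now fix the $d_2$ repeated indices, condition on their measures, and split
 the sum according to the relative order of the $d_1$ other indices. Each part
 is a sum of martingale differences in its largest index. Applying (P2) $d_1$
 times bounds its $L^p$ norm by a constant times
 $(\sum\beta(\mathbf n)^2)^{1/2}$, the sum being over these $d_1$ indices. We
 then sum over the $O(M^{d_2})$ values of the repeated indices. By
 Cauchy--Schwarz and \eqref{eq:beta}, the class contributes
 $O(\ell^\gamma M^{d_2+(d_1-1)/2})$. Hence
 \begin{equation}\label{eq:Sr}
  \norm{S_r(x)}_{(p)}\lesssim\ell^{1-r/k}M^{(r-1)/2}
  =x^{\theta_k}M^{-(r-1)(1/2-1/k)}.
 \end{equation}
 For $k\geq3$ and $p=12k$, this shows that $|S_r(x)|>x^{\theta_k}$ has
 probability $O(x^{-2})$. By the Borel--Cantelli lemma, almost surely
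 $R_k(B;x)=c_kx+O(x^{\theta_k})$ for integers $x$, and then for real $x$ by
 monotonicity. Lemma~\ref{lem:integers} completes the proof.
\end{proof}

\section{The critical case $k=2$}\label{sec:critical}

For $k=2$, the estimate \eqref{eq:Sr} reads
$\norm{S_2(x)}_{(p)}\lesssim x^{1/4}$. This is the desired order at each $x$,
but there is no saving with which to treat all $x$ at once. We therefore hold
part of the density in reserve and discretize it later, in blocks of
decreasing density. Each block cancels the exceptionally large errors assigned
to it by earlier blocks.

Throughout this section, $j_0$ is a sufficiently large absolute constant, and
implied constants may depend on it.

\subsection{Cells, blocks, and error coefficients}\label{sec:setup}

Let $\lambda(x)=400x^{-1/2}$ on $(0,\infty)$. For $j\geq j_0$ and
$2^j\leq n<8\cdot2^j$, the \emph{reserve cell} $(j,n)$ is the interval
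$[n2^j,(n+1)2^j]$, carrying the constant density $7\cdot2^{-j}$. For fixed
$j$, these cells cover $[4^j,8\cdot4^j]$. Their total density, summed over all
$j$, is at most $14\sqrt8\,x^{-1/2}\leq\lambda/10$ almost everywhere.

The remaining density lies between $0.9\lambda$ and $\lambda$. We cut it into
consecutive \emph{bulk cells} of mass $7$. Since $0.9>6/7$,
Lemma~\ref{lem:cubature} applies to every bulk cell with left endpoint at
least $4^{j_0}$. The finitely many other bulk cells are called \emph{initial}.

Write $I_\alpha$ and $\rho_\alpha$ for the interval and the density of a cell
$\alpha$ of either kind. Thus $\sum_\alpha\rho_\alpha=\lambda$, the intervals
have bounded overlap, and $|I_\alpha|\asymp(1+s)^{1/2}$ for $s\in I_\alpha$.

\begin{definition}[Admissible function]
 A function $u=\sum_\alpha u_\alpha$ is \emph{admissible} if each $u_\alpha$
 is real, continuous, and supported in $I_\alpha$, and $u_\alpha''$ is a
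 measure of total variation at most $14$. The cell $\alpha$ is \emph{filled}
 if $\rho_\alpha+u_\alpha''$ is a sum of seven unit point masses.
\end{definition}

A measure on $I_\alpha$ that annihilates affine functions is the second
derivative of a continuous function supported in $I_\alpha$. Every admissible
function satisfies, for $x\geq0$ and every interval $J$,
\begin{equation}\label{eq:admissible}
 |u'|\lesssim1,\qquad |u(x)|\lesssim1+x^{1/2},\qquad
 |u''|(J)\lesssim1+|J|^{1/2}.
\end{equation}
Let $u_0$ be the admissible function that fills each initial cell with seven
points at its barycenter and has no other components.

Put $T_j=\lfloor j/8\rfloor$. The \emph{level} of an integer $n$ at scale $j$
is
\[
 \min\{T_j,\max\{v_3(n),v_5(n)\}\},
\]
where $v_3$ and $v_5$ are the $3$-adic and $5$-adic valuations. For $j\geq j_0$
and $0\leq t\leq T_j$, the \emph{block} $(j,t)$ consists of the reserve cells
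$(j,n)$ with $n$ of level $t$. The block $(j,0)$ also includes the bulk cells
with left endpoint in $[4^j,4^{j+1})$. Every cell that is not initial belongs
to exactly one block. The block $(j,t)$ has $O(2^{j-t})$ cells, all of length
$\asymp2^j$ and contained in $[4^j,8\cdot4^j]$.

Our task is to fill all cells while controlling the third derivative of $u*u$.
We measure it with wavelets. Fix real, compactly supported
$\varphi,\psi\in C^{221}(\R)$ such that $\psi$ annihilates polynomials of
degree less than $110$, and the functions $\varphi(x-b)$ and
$2^{h/2}\psi(2^hx-b)$, with $h\geq0$ and $b\in\Z$, form an orthonormal basis of
$L^2(\R)$; see \cite{Daubechies}. Fix also a smooth $\chi$ supported in
$[3,15]$ such that the functions $\chi_i(x)=\chi(4^{-i}x)$, $i\in\Z$, sum to
$1$ for $x>0$.

For $i\geq j_0-1$ and $h\geq0$, put $\delta=2^{i-h}$. Consider the functions
$\delta^3\psi(x/\delta-b)$, together with $\delta^3\varphi(x/\delta-b)$ when
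$h=0$. List those whose supporting interval meets $[3\cdot4^i,15\cdot4^i]$ as
$e_\nu$, $\nu\in\Lambda_{i,h}$, and denote that interval by $J_\nu$. For fixed
$(i,h)$, the intervals $J_\nu$ have bounded overlap, and
\[
 |J_\nu|\asymp\delta,\qquad
 J_\nu\subset[2.5\cdot4^i,15.5\cdot4^i],\qquad
 \#\Lambda_{i,h}\lesssim2^{i+h},\qquad |e_\nu'''|\lesssim1.
\]
For $Z\in L^2_{\rm loc}$, we have the $L^2$ expansion
\begin{equation}\label{eq:expansion}
 \chi_iZ=\sum_{h\geq0}\sum_{\nu\in\Lambda_{i,h}}c_\nu(Z)e_\nu,
 \qquad c_\nu(Z):=\delta^{-7}\int\chi_iZe_\nu\dd x.
\end{equation}
Moreover, for $\nu\in\Lambda_{i,h}$ and $0\leq r\leq110$,
\begin{equation}\label{eq:coefficient}
 |c_\nu(Z)|\lesssim2^{-(r-3)h}\sum_{a=0}^r
 2^{i(a-3)}\frac1\delta\int_{J_\nu}|D^aZ|,
\end{equation}
where $D^rZ$ may be a measure. For $h\geq1$, this follows from $r$
integrations by parts, the vanishing moments of $\psi$, and
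$|D^a\chi_i|\lesssim2^{-ia}$. For $h=0$, the term $a=0$ alone bounds
$|c_\nu(Z)|$.

\subsection{Completion by one block}

We first estimate the error caused by discretizing a block.

\begin{lemma}[Discretization estimate]\label{lem:rounding}
 Let $u$ be admissible. Apply Lemma~\ref{lem:cubature} independently on the
 cells $I_\alpha$ of the block $(j,t)$, with any densities that satisfy its
 hypotheses and are $O(2^{-j})$. Write the discrepancies as
 $\xi_\alpha=\zeta_\alpha''$, with $\zeta_\alpha$ supported in $I_\alpha$, and
 put $\zeta=\sum_\alpha\zeta_\alpha$. Then
 $\E\|\widehat\zeta\|_4^4\lesssim2^{9j}$. Moreover, for $i\geq j-1$,
 $0\leq h\leq i$, and $\nu\in\Lambda_{i,h}$,
 \begin{equation}\label{eq:rounding}
  \norm{c_\nu(2u*\zeta+\zeta*\zeta)}_{(p)}
  \lesssim\min\{2^{i-h},2^{j-t}\}^{1/2}.
 \end{equation}
\end{lemma}

\begin{proof}
 The $O(2^j)$ variables $\widehat\zeta_\alpha(\omega)$ are independent,
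 centered, and $O(\min\{4^j,\omega^{-2}\})$. Hence
 $\E|\widehat\zeta(\omega)|^4\lesssim4^j\min\{4^j,\omega^{-2}\}^4$, and
 integration gives the first claim.

 Let $g$ be $u$ or one of the $\zeta_\beta$. On $[0,16\cdot4^i]$, we have
 $|g|\lesssim2^i$ and $|g'|\lesssim1$. Also
 $\norm{\zeta_\alpha}_1\lesssim4^j$, $\norm{\zeta_\alpha'}_1\lesssim2^j$, and
 $|\xi_\alpha|(\R)\lesssim1$. It follows that
 $|D^a(\zeta_\alpha*g)|\lesssim2^{i(3-a)}$ on $J_\nu$ for $0\leq a\leq3$. The
 cases $r=3$ and $r=4$ of \eqref{eq:coefficient} now give
 \begin{equation}\label{eq:two-bounds}
  |c_\nu(\zeta_\alpha*g)|\lesssim1,\qquad
  |c_\nu(\zeta_\alpha*g)|\lesssim2^{-h}+(|\xi_\alpha|*|g''|)(J_\nu).
 \end{equation}
 The measure $\sum_\alpha\E|\xi_\alpha|$ has density $O(2^{-j})$ and is
 supported in $[4^j,8\cdot4^j]$. Its convolution with itself has bounded
 density, and by \eqref{eq:admissible} so does its convolution with $|u''|$.
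 Consequently,
 \[
  \sum_\alpha\E|c_\nu(\zeta_\alpha*u)|\lesssim\min\{2^{i-h},2^{j-t}\},
 \]
 where the second bound comes from the number of cells. The minimum is at
 least $1$, so (P1) proves \eqref{eq:rounding} for the term $u*\zeta$.

 The coefficient $c_\nu(\zeta_\alpha*\zeta_\beta)$ vanishes unless
 $I_\alpha+I_\beta$ meets $J_\nu$. This forces $i\leq j+1$ and
 $|J_\nu|\lesssim2^j$. Thus each $\alpha$ has $O(1)$ partners $\beta$, and only
 $O(1)$ cells are their own partners. The latter contribute $O(1)$. The pairs
 with $\alpha\neq\beta$ split into $O(1)$ matchings, and within each matching
 the terms are independent, centered, and bounded. By \eqref{eq:two-bounds},
 the sum of their expected absolute values is again
 $O(\min\{2^{i-h},2^{j-t}\})$. Another application of (P1) finishes the proof.
\end{proof}

The next lemma constructs the correction to the density of a block. It is
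stated in the variable $s=x/2^j$, in which the reserve cells have unit length.

\begin{lemma}[Cancellation by covariance]\label{lem:covariance}
 Let $(j,t)$ be a block, $m=2^j$, $0<\eps\leq1$, and $\kappa=\eps2^{-50t}$.
 Let $Y_0$ be real and supported in $[2.5m,15.5m]$, with
 \begin{equation}\label{eq:Y0}
  \norm{Y_0}_{H^r}\lesssim\eps m2^{(r-100)t},\qquad0\leq r\leq221.
 \end{equation}
 There is a real random function $\tilde v\in H^{110}$ with the following
 properties.
 \begin{enumerate}
  \item[(a)] It is supported in the union of the open intervals $(n,n+1)$ with
  $m\leq n<8m$ and $n$ of level $t$. Moreover, $|\tilde v''|\leq1$ and
  $\E\|\widehat{\tilde v}\|_4^4\lesssim m^2$.
  \item[(b)] For every real, compactly supported $V\in L^2$ with
  $\|\widehat V\|_4\lesssim2^{9t/4}m^{1/2}$, we have
  \[
   \tilde v*\tilde v+2\tilde v*V=-Y_0+z_1+z_2.
  \]
  The functions $z_1,z_2$ are supported in
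  $[2m,16m]\cup([m,8m]+\operatorname{supp}V)$ and satisfy
  \begin{align}
   \norm{D^az_1(s)}_{(p)}&\lesssim2^{-18t}m^{1/2},
    &&s\in\R,\quad0\leq a\leq4,\label{eq:z1}\\
   \E\norm{z_2}_{H^{110}}^2&\lesssim_N\kappa^Nm^2,
    &&N\geq1.\label{eq:z2}
  \end{align}
 \end{enumerate}
 The constants are independent of $j$, $t$, and $\eps$.
\end{lemma}

\begin{proof}
 \emph{Step 1: a weight on the block.}
 The set $S$ of integers of level $t$ is periodic with period $P=15^{t+1}$,
 and $P\leq m/100$. We claim that $S+S=\Z$. Given $n_1\in\Z$, use the Chinese
 remainder theorem to choose $n$ with
 \[
  n\equiv\pm3^t\pmod{3^{t+1}},\qquad n_1-n\equiv\pm5^t\pmod{5^{t+1}}.
 \]
 The signs can be chosen so that $3^{t+1}\nmid n_1-n$ and $5^{t+1}\nmid n$.
 Then both $n$ and $n_1-n$ belong to $S$.

 Fix $w_0\in C_c^\infty(0,1)$ and $w_1\in C_c^\infty(1,8)$ with values in
 $[0,1]$, equal to $1$ on $[0.1,0.9]$ and $[1.1,7.9]$, respectively. Put
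 \[
  w(s):=w_1(s/m)\sum_{n\in S}w_0(s-n).
 \]
 Given $s\in[2.5m,15.5m]$, choose an integer $n_1$ with $s-n_1\in[1/2,3/2]$.
 There are $\gtrsim m/P$ integers $n$ with $|n-n_1/2|\leq m/10$ and
 $n,n_1-n\in S$. Each contributes at least $0.3$ to $(w*w)(s)$. Hence, for
 each fixed $a$,
 \begin{equation}\label{eq:weight}
  w*w\gtrsim\frac mP\ \text{ on }[2.5m,15.5m],\qquad
  |D^a(w*w)|\lesssim m,\qquad\|\widehat{D^aw}\|_1\lesssim P.
 \end{equation}
 The last bound holds because a $P$-periodic function that is $O(1)$ together
 with its derivative has Fourier coefficients of $\ell^1$ norm $O(P)$.

 \emph{Step 2: the Gaussian process.}
 Let $K=-Y_0/(w*w)$, extended by zero. By \eqref{eq:Y0} and \eqref{eq:weight},
 $\norm K_{H^r}\lesssim P^{r+1}m^{-1}\norm{Y_0}_{H^r}\lesssim\eps2^{(5r-96)t}$.
 In particular,
 \begin{equation}\label{eq:K}
  \norm K_{H^9}\lesssim\kappa,\qquad\norm K_{H^{221}}\lesssim\kappa^{-21}.
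 \end{equation}
 Expand $K$ on $[0,32m]$ as
 $K(s)=\sum_{l\geq0}a_l\cos(\omega_ls+\phi_l)$, where $a_l\geq0$,
 $\omega_l=2\pi l/(32m)$, and $\phi_0\in\{0,\pi\}$. With independent standard
 Gaussian variables $g_l$, define
 \[
  \Gamma(s):=\sum_la_l\cos(\omega_ls),\qquad
  G(s):=\sum_l\sqrt{2a_l}\,g_l\cos(\omega_ls+\phi_l/2),\qquad v:=wG.
 \]
 By Parseval's identity, $\Gamma$ has the same Sobolev norms over a period as
 $K$. The product formula for cosines gives
 \begin{equation}\label{eq:covariance}
  C(s,s'):=\E v(s)v(s')=w(s)w(s')\bigl(\Gamma(s-s')+K(s+s')\bigr).
 \end{equation}
 Consequently, for $0\leq a,b\leq110$,
 \begin{equation}\label{eq:C}
  \|\partial_s^a\partial_{s'}^bC\|_{L^2(\R^2)}^2\lesssim m\norm K_{H^{a+b}}^2,
  \qquad\E|D^av(s)|^2\lesssim\norm K_{H^{2a+1}}.
 \end{equation}
 For the second bound, we used $\E|D^aG(s)|^2\leq2|D^{2a}\Gamma(0)|$ and the
 Sobolev embedding on a unit interval. In particular, $v\in H^{110}$ almost
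 surely.

 \emph{Step 3: the main terms.}
 Define $z_1:=v*v+2v*V+Y_0$. By \eqref{eq:covariance} and the choice of $K$,
 \[
  \E(v*v)(s)+Y_0(s)=\frac12\int_{-7m}^{7m}
  w\Bigl(\frac{s+y}2\Bigr)w\Bigl(\frac{s-y}2\Bigr)\Gamma(y)\dd y.
 \]
 By Cauchy--Schwarz, this function and its first four derivatives are
 $O(\kappa m^{1/2})$.

 Let $a\leq4$. Wick's formula expresses the variance of
 $D^a(v*v)(s)=\int D^av(y)v(s-y)\dd y$ as
 \[
  \iint\Bigl[(\partial_1^a\partial_2^aC)(y,y')\,C(s-y,s-y')
  +(\partial_1^aC)(y,s-y')\,(\partial_1^aC)(y',s-y)\Bigr]\dd y\dd y'.
 \]
 By Cauchy--Schwarz, \eqref{eq:K}, and \eqref{eq:C}, this is $O(\kappa^2m)$.

 Finally, $D^a(v*V)(s)$ is a linear combination of the centered Gaussian
 variables $\int F\,D^bG$, where $0\leq b\leq a$ and
 $F(y)=D^{a-b}w(y)V(s-y)$. With $\check F(y)=F(-y)$, we have
 \[
  \E\abs{\int F\,D^bG}^2
  \leq2\sum_la_l\omega_l^{2b}|\widehat F(\omega_l)|^2
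  =2\abs{\int_{-7m}^{7m}(F*\check F)\,D^{2b}\Gamma}
  \lesssim\kappa\|\widehat F\|_4^2.
 \]
 Young's inequality and \eqref{eq:weight} give
 $\|\widehat F\|_4\lesssim P\|\widehat V\|_4\lesssim2^{7t}m^{1/2}$. Since
 $\kappa^{1/2}\leq2^{-25t}$, these three estimates and (P3) prove
 \eqref{eq:z1}.

 \emph{Step 4: truncation.}
 Let $v_n=v\mathbf1_{[n,n+1]}$. These functions belong to $H^{110}$, because
 $w$ vanishes near the integers. Fix a smooth $\eta:[0,\infty)\to[0,1]$ with
 $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$, and put
 \[
  v^\sharp:=\sum_n\eta\bigl(\norm{v_n}_{H^3}^2\bigr)v_n,\qquad
  \tilde v:=v-v^\sharp.
 \]
 Since $\norm{f''}_\infty^2\leq\frac12\norm f_{H^3}^2$, we have
 $|\tilde v''|\leq1$. The support condition in (a) is also satisfied. We claim
 that
 \begin{equation}\label{eq:L4}
  \E\|\widehat v\|_4^4\lesssim\kappa^2m^2,\qquad
  \E\|\widehat{D^av^\sharp}\|_4^4\lesssim_N\kappa^Nm^2
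  \quad(0\leq a\leq110,\ N\geq1).
 \end{equation}
 By Fatou's lemma, it suffices to prove this uniformly for the finite partial
 sums of the series defining $G$. Truncating the Fourier series of $K$ and
 $\Gamma$ does not increase their Sobolev norms over a period, so the bounds
 \eqref{eq:C} remain valid.

 The variable $X(\omega)=\widehat{D^av^\sharp}(\omega)$ is an odd function of
 $(g_l)$ and is therefore centered. Set
 \[
  \mathcal Q(s,s'):=\sum_l
  \partial_{g_l}D^av^\sharp(s)\;\partial_{g_l}D^av^\sharp(s').
 \]
 Then $|\nabla_gX(\omega)|^2$ is the Fourier transform of
 $y\mapsto\int\mathcal Q(s+y,s)\dd s$, and $\mathcal Q$ is supported in
 $[m,8m]^2$. By (P4), Plancherel's theorem, and Cauchy--Schwarz,
 \begin{equation}\label{eq:pisier}
  \E\int|X(\omega)|^4\dd\omega\lesssim m\,\E\norm{\mathcal Q}_{L^2(\R^2)}^2.
 \end{equation}

 Let $\mathcal J_n$ be the derivative at $v_n$ of the map
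 $f\mapsto\eta(\norm f_{H^3}^2)f$ on $H_0^{110}(n,n+1)$. Explicitly,
 \[
  \mathcal J_nf=\eta\bigl(\norm{v_n}_{H^3}^2\bigr)f
  +2\eta'\bigl(\norm{v_n}_{H^3}^2\bigr)\langle v_n,f\rangle_{H^3}v_n.
 \]
 Its operator norm satisfies
 \[
  \norm{\mathcal J_n}\lesssim
  (1+\norm{v_n}_{H^{110}})\mathbf1_{\{\norm{v_n}_{H^3}\geq1\}}.
 \]
 By \eqref{eq:K}, \eqref{eq:C}, (P3), and Minkowski's inequality,
 \[
  \E\norm{v_n}_{H^3}^{2N}\lesssim_N\kappa^N,\qquad
  \E\norm{v_n}_{H^{110}}^8\lesssim\kappa^{-84}.
 \]
 Since $N$ is arbitrary, the inequalities of Markov and Cauchy--Schwarz yield
 $\E\norm{\mathcal J_n}^4\lesssim_N\kappa^N$ for every $N$.

 Let $C_{n,n'}$ be the restriction of $C$ to $[n,n+1]\times[n',n'+1]$. On this
 square, $\mathcal Q=(D^a\mathcal J_n\otimes D^a\mathcal J_{n'})C_{n,n'}$. The
 norm of a tensor product of Hilbert space operators is the product of their
 norms. Hence, by \eqref{eq:K} and \eqref{eq:C},
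 \[
  \E\norm{\mathcal Q}_2^2
  \leq\max_n\E\norm{\mathcal J_n}^4
  \sum_{n,n'}\norm{C_{n,n'}}_{H^{110}\otimes H^{110}}^2
  \lesssim_N\kappa^{N-42}m.
 \]
 With \eqref{eq:pisier}, this proves the second bound in \eqref{eq:L4}. The
 first follows from \eqref{eq:pisier} with $v$ in place of $D^av^\sharp$, in
 which case $\mathcal Q=C$.

 The remaining assertion of (a) follows from \eqref{eq:L4}. For (b), the
 remainder is $z_2=-v^\sharp*(2v-v^\sharp+2V)$, and H\"older's inequality gives
 \[
  \norm{z_2}_{H^{110}}\lesssim\sum_{a\leq110}\|\widehat{D^av^\sharp}\|_4
  \bigl(\|\widehat v\|_4+\|\widehat{v^\sharp}\|_4+\|\widehat V\|_4\bigr).
 \]
 Since $2^{9t/4}\leq\kappa^{-1}$, Cauchy--Schwarz and \eqref{eq:L4} prove
 \eqref{eq:z2}.
\end{proof}

We combine the two lemmas. For a block $(j,t)$ and indices $i\geq j-1$ and
$h\geq0$, define
\begin{equation}\label{eq:tau}
 \tau=\tau(j,t;i,h):=t+h+(i-j)+3.
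\end{equation}

\begin{theorem}[Completion by one block]\label{thm:completion}
 There are absolute constants $C_1\geq\|\widehat{u_0}\|_4$ and $\eps\in(0,1)$
 with the following property. Let $(j,t)$ be a block, and let $u$ be an
 admissible function whose components on the cells of this block vanish.
 Suppose that
 \begin{equation}\label{eq:u-hypothesis}
  \operatorname{supp}u\subset[0,8\cdot4^{j+t}],\qquad
  \|\widehat u\|_4\leq3C_12^{9(j+t)/4}.
 \end{equation}
 Let
 \begin{equation}\label{eq:Y-hypothesis}
  Y=\sum_{h=0}^t\sum_{\nu\in\Lambda_{j,h}}y_\nu e_\nu,\qquad
  y_\nu\in\R,\qquad\norm y_{\ell^2}\leq\eps2^{j-100t}.
 \end{equation}
 Then the cells of the block can be filled so that the resulting admissible
 function $u^+$ satisfies
 \begin{equation}\label{eq:increment}
  \|\widehat{u^+}-\widehat u\|_4\leq C_12^{9j/4},
 \end{equation}
 and the function $Z:=u^+*u^+-u*u+Y$ satisfies
 \begin{equation}\label{eq:excess}
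  \Biggl(\sum_{\nu\in\Lambda_{i,h}}
  \bigl(|c_\nu(Z)|-\eps^{-2}2^{i/2-\tau/8}\bigr)_+^2\Biggr)^{1/2}
  \leq\eps2^{i-104\tau}
 \end{equation}
 for all $i\geq j-1$ and $0\leq h\leq i$. Moreover, $\chi_iZ=0$ for $i<j-1$.
\end{theorem}

\begin{proof}
 Put $m=2^j$, $Y_0(s)=m^{-3}Y(ms)$, and $V(s)=m^{-1}u(ms)$. The part of $Y_0$
 with a given $h$ has $H^r$ norm $O(2^{(r-7/2)h}\norm y_{\ell^2})$, so
 \eqref{eq:Y0} holds. Also
 $\|\widehat V\|_4=m^{-7/4}\|\widehat u\|_4\leq3C_12^{9t/4}m^{1/2}$.

 Let $\tilde v$ be given by Lemma~\ref{lem:covariance}, and set
 $\tilde u(x)=m\tilde v(x/m)$. On each reserve cell of the block, add
 $\tilde u''$ to the density $7/m$. The corrected density lies between $6/m$
 and $8/m$, and its mass and first moment are unchanged. The bulk cells of the
 block, if any, keep their densities. Conditionally on $\tilde v$, apply
 Lemma~\ref{lem:rounding} with these densities and the admissible function
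 $u+\tilde u$. Then $u^+=u+\tilde u+\zeta$ is admissible and fills the block.

 The two lemmas give $\E\|\widehat{u^+}-\widehat u\|_4^4\lesssim2^{9j}$, with a
 constant that depends on neither $u$ nor $\eps$. We may therefore fix $C_1$ so
 that \eqref{eq:increment} holds with probability at least $3/4$. The
 constants below may depend on $C_1$, but not on $\eps$.

 We have $Z=Z_1+Z_2+Z_3$, where
 \[
  Z_l(x)=m^3z_l(x/m)\quad(l=1,2),\qquad Z_3=2(u+\tilde u)*\zeta+\zeta*\zeta.
 \]
 All three functions are supported in $[4^j,16\cdot4^{j+t}]$. Their products
 with $\chi_i$ thus vanish unless $j-1\leq i\leq j+t+1$. In this range,
 $\tau\leq2t+h+4$.

 Let $\nu\in\Lambda_{i,h}$ with $h\leq i$. By \eqref{eq:coefficient} with
 $r=4$ and \eqref{eq:z1},
 \[
  \norm{c_\nu(Z_1)}_{(p)}
  \lesssim2^{-h}\sum_{a\leq4}2^{(i-j)(a-3)}2^{-18t}2^{j/2}
  \lesssim2^{i/2-\tau/4}.
 \]
 The same bound holds for $Z_3$, because the minimum in \eqref{eq:rounding} is
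 at most the geometric mean of its two entries. For $L>0$, we have
 $\E(|X|-L)_+^2\leq L^{2-p}\E|X|^p$. Taking $p=1690$, so that
 $(p-2)/8=211$, we obtain
 \[
  \E\bigl(|c_\nu(Z_1+Z_3)|-\eps^{-2}2^{i/2-\tau/8}\bigr)_+^2
  \lesssim\eps^42^{i-211\tau}.
 \]
 The number of indices $\nu$ is $O(2^{i+\tau})$, so the sum of these
 expectations is $O(\eps^42^{2i-210\tau})$.

 For $Z_2$, we use \eqref{eq:coefficient} with $r=110$. Cauchy--Schwarz and the
 bounded overlap of the $J_\nu$ give
 \[
  \sum_{\nu\in\Lambda_{i,h}}|c_\nu(Z_2)|^2
  \lesssim2^{-214h}\sum_{a\leq110}
  2^{2(i-j)(a-3)}2^{h+j-i}\norm{D^az_2}_2^2
  \lesssim2^{-213h+214t}\norm{z_2}_{H^{110}}^2.
 \]
 By \eqref{eq:z2} with $N=13$, the expectation is again
 $O(\eps^42^{2i-210\tau})$.

 Since $(|X+X'|-L)_+\leq(|X|-L)_++|X'|$, Markov's inequality shows that
 \eqref{eq:excess} fails for a given pair $(i,h)$ with probability
 $O(\eps^22^{-2\tau})$. The sum over $i\geq j-1$ and $h\geq0$ is $O(\eps^2)$.
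 We fix $\eps$ so that it is below $1/4$. Then \eqref{eq:increment} and all the
 bounds \eqref{eq:excess} hold together with positive probability.
\end{proof}

\subsection{Optimal sets for two summands}

It remains to order the blocks so that every excess in \eqref{eq:excess} is
either cancelled by a later block or is already negligible.

\begin{theorem}[Optimal sets for $k=2$]\label{thm:critical}
 For every $c>0$, there is a set $A$ of positive integers such that
 $R_2(A;N)=cN+O(N^{1/4})$.
\end{theorem}

\begin{proof}
 \emph{The iteration.}
 Start from $u_0$ and treat the blocks $(j,t)$ in increasing order of $j+t$,
 breaking ties arbitrarily. Each block has finitely many predecessors. When
 $(j,t)$ is reached, let $Y_{j,t}$ be the sum of the functions assigned to it
 by the rule below. Apply Theorem~\ref{thm:completion} with $Y=Y_{j,t}$, and
 call the resulting error $Z_{j,t}$.

 For $i\geq j-1$, $0\leq h\leq i$, and $\nu\in\Lambda_{i,h}$, write
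 $c_\nu(Z_{j,t})=c_\nu'+c_\nu''$, where $c_\nu'$ is the point of
 $[-\eps^{-2}2^{i/2-\tau/8},\eps^{-2}2^{i/2-\tau/8}]$ nearest to
 $c_\nu(Z_{j,t})$. If $(i,\tau)$ is a block, assign the function
 $\sum_{\nu\in\Lambda_{i,h}}c_\nu''e_\nu$ to it. By \eqref{eq:tau},
 \[
  (i+\tau)-(j+t)=2(i-j)+h+3\geq1,
 \]
 so this block has not yet been treated. If $(i,\tau)$ is not a block, then
 $\tau>T_i$ or $i=j_0-1$. In either case $2^i\lesssim2^{8\tau}$, and
 \eqref{eq:excess} gives $|c_\nu''|\lesssim2^{-\tau}$.

 We check the hypotheses of Theorem~\ref{thm:completion}. A block $(i,\tau)$
 receives functions only from triples $(j,t,h)$ for which the nonnegative
 integers $t$, $h$, and $i-j+1$ have sum $\tau-2$. There are at most
 $\tau^2\leq2^{4\tau}$ such triples, and each has $h\leq\tau$. Thus
 \eqref{eq:excess} implies \eqref{eq:Y-hypothesis} for this block. Every
 predecessor $(j',t')$ of $(j,t)$ has $j'+t'\leq j+t$, which gives the support
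 condition in \eqref{eq:u-hypothesis}. By \eqref{eq:increment}, the current
 function $u$ also satisfies
 \[
  \|\widehat u\|_4\leq C_1+C_12^{9(j+t)/4}\sum_{l\geq0}(l+1)2^{-9l/4}
  \leq3C_12^{9(j+t)/4}.
 \]
 The iteration therefore continues indefinitely.

 \emph{The remaining error.}
 From now on, $u$ denotes the final admissible function, in which every cell is
 filled. Only finitely many blocks affect any bounded interval, and
 \begin{equation}\label{eq:telescope}
  u*u=u_0*u_0+\sum_{j,t}Z_{j,t}-\sum_{j,t}Y_{j,t}.
 \end{equation}
 Expand each $Z_{j,t}=\sum_i\chi_iZ_{j,t}$ by \eqref{eq:expansion}. The
 assigned terms cancel the last sum in \eqref{eq:telescope} exactly. What
 remains has the form
 \[
  u*u=u_0*u_0+\sum_{i\geq j_0-1}\sum_{h\geq0}\sum_{\nu\in\Lambda_{i,h}}d_\nu e_\nu.
 \]
 For $h\leq i$, the coefficient $d_\nu$ consists of the numbers $c_\nu'$ and
 the unassigned numbers $c_\nu''$. Hence
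 \begin{equation}\label{eq:low}
  |d_\nu|\lesssim\sum_{j\leq i+1}\sum_{t\geq0}2^{i/2-\tau(j,t;i,h)/8}
  \lesssim2^{i/2-h/8}.
 \end{equation}

 For $h>i$, we have $d_\nu=c_\nu(u*u-u_0*u_0+\sum Y_{j,t})$. On
 $[0,16\cdot4^i]$, the derivative of order $a\leq3$ of each of these three
 functions is $O(2^{i(4-a)})$. For the two convolutions this follows from
 \eqref{eq:admissible}. For the sum it follows from \eqref{eq:Y-hypothesis},
 since only $j\leq i+1$ contributes. Thus \eqref{eq:coefficient} with $r=3$
 gives $|d_\nu|\lesssim2^i$.

 Let $Z^{\rm lo}$ consist of $u_0*u_0$ and the terms with $h\leq i$, and let
 $Z^{\rm hi}$ consist of the terms with $h>i$. A large $x$ lies in $J_\nu$ only
 if $4^i\asymp x$, and then for $O(1)$ indices $\nu$ for each $h$. Using
 \eqref{eq:low} and $|e_\nu|\lesssim2^{3(i-h)}$, we obtain, for large $x$,
 \begin{equation}\label{eq:final}
  |D^3Z^{\rm lo}(x)|\lesssim x^{1/4},\qquad|Z^{\rm hi}(x)|\lesssim x^{1/2}.
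 \end{equation}

 \emph{Counting the sums.}
 The measure $\lambda+u''$ is the counting measure of a sequence $B$ of
 nonnegative real numbers, whose counting function is $800x^{1/2}+O(1)$. Put
 $c_0=400^2\pi$, the constant value of $\lambda*\lambda$. As distributions on
 $(0,\infty)$,
 \[
  R_2(B;x)-c_0x=1600\int(x-s)_+^{1/2}\,u''(\mathrm ds)
  +D^3Z^{\rm lo}(x)+D^3Z^{\rm hi}(x).
 \]
 The first term on the right is $O(x^{1/4})$ by Lemma~\ref{lem:linear}, and the
 second is $O(x^{1/4})$ by \eqref{eq:final}.

 Integrate this identity against a smooth probability density supported in
 $[x,x+x^{1/4}]$ and obtained by rescaling a fixed bump function. Its third
 derivative has $L^1$ norm $O(x^{-3/4})$, so the last term contributes
 $O(x^{-1/4})$. Since $R_2(B;\cdot)$ is nondecreasing, we get
 $R_2(B;x)\leq c_0x+O(x^{1/4})$. A density supported in $[x-x^{1/4},x]$ gives
 the corresponding lower bound. Lemma~\ref{lem:integers} now proves the
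 theorem.
\end{proof}

Theorems~\ref{thm:lower}, \ref{thm:higher}, and \ref{thm:critical} together
prove Theorem~\ref{thm:main}.

\section{Concluding remarks}

Theorem~\ref{thm:main} determines the least order of the error for every number
of summands. For $k\geq3$, the terms of higher degree in the discrepancy are
smaller than $N^{\theta_k}$ by a power of $N$, and independent cubature rules
suffice. For $k=2$, the quadratic term has the same size as the linear one, and
its large values have to be cancelled. In view of Hardy's theorem, the
pairwise sums of the resulting set are distributed more evenly than the sums of
two squares.

In the completion of Wu and Zhuang \cite{WZ}, the correction enters linearly,
and each block is larger than all earlier ones. In
Theorem~\ref{thm:completion}, the correction acts through its convolution
square, and the blocks at a given scale become sparser. Such a block can still
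reach every sum at its scale because its set of levels $S$ satisfies
$S+S=\Z$.

Our sets are not explicit, and we have made no attempt to optimize constants.
It would be interesting to find an explicit set with error $O(N^{1/4})$, and to
determine the infimum of $\limsup N^{-\theta_k}|R_k(A;N)-cN|$ over all $A$.
Main terms $cN^\beta$ with $\beta\neq1$, as considered in
\cite{Vaughan,DaiPan}, are not treated here.

{\small
\begin{thebibliography}{99}

\bibitem{Burkholder}
D.~L. Burkholder, \emph{Distribution function inequalities for martingales},
Ann. Probab., 1 (1973), pp.~19--42.

\bibitem{ChenTang}
Y.-G. Chen and M.~Tang, \emph{A quantitative Erd\H{o}s--Fuchs theorem and its
generalization}, Acta Arith., 149 (2011), pp.~171--180.

\bibitem{DaiPan}
L.-X. Dai and H.~Pan, \emph{Inverse Erd\H{o}s--Fuchs theorem for $k$-fold
sumsets}, J. Number Theory, 140 (2014), pp.~1--12.

\bibitem{Daubechies}
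I.~Daubechies, \emph{Ten Lectures on Wavelets}, SIAM, Philadelphia, 1992.

\bibitem{LKK}
K.~de Leeuw, J.-P. Kahane, and Y.~Katznelson, \emph{Sur les coefficients de
Fourier des fonctions continues}, C. R. Acad. Sci. Paris S\'er. A, 285 (1977),
pp.~1001--1003.

\bibitem{EF}
P.~Erd\H{o}s and W.~H.~J. Fuchs, \emph{On a problem of additive number theory},
J. London Math. Soc., 31 (1956), pp.~67--73.

\bibitem{Hardy}
G.~H. Hardy, \emph{On Dirichlet's divisor problem}, Proc. London Math. Soc.
(2), 15 (1916), pp.~1--25.

\bibitem{Janson}
S.~Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press,
Cambridge, 1997.

\bibitem{KR}
J.~H. Kim and J.~R. Roche, \emph{Covering cubes by random half cubes, with
applications to binary neural networks}, J. Comput. System Sci., 56 (1998),
pp.~223--252.

\bibitem{MV}
H.~L. Montgomery and R.~C. Vaughan, \emph{On the Erd\H{o}s--Fuchs theorems}, in
A Tribute to Paul Erd\H{o}s, Cambridge University Press, Cambridge, 1990,
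pp.~331--338.

\bibitem{Pisier}
G.~Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in
Probability and Analysis, Lecture Notes in Math. 1206, Springer, Berlin, 1986,
pp.~167--241.

\bibitem{PWW}
G.~Puccetti, B.~Wang, and R.~Wang, \emph{Complete mixability and asymptotic
equivalence of worst-possible VaR and ES estimates}, Insurance Math. Econom.,
53 (2013), pp.~821--828.

\bibitem{Randol}
B.~Randol, \emph{A lattice-point problem. II}, Trans. Amer. Math. Soc., 125
(1966), pp.~101--113.

\bibitem{Ruzsa}
I.~Z. Ruzsa, \emph{A converse to a theorem of Erd\H{o}s and Fuchs}, J. Number
Theory, 62 (1997), pp.~397--402.

\bibitem{Tang}
M.~Tang, \emph{On a generalization of a theorem of Erd\H{o}s and Fuchs},
Discrete Math., 309 (2009), pp.~6288--6293.

\bibitem{Vaughan}
R.~C. Vaughan, \emph{On the addition of sequences of integers}, J. Number
Theory, 4 (1972), pp.~1--16.

\bibitem{WZ}
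H.-N. Wu and X.~Zhuang, \emph{Nested QMC designs on spheres},
arXiv:2609.15767, 2026.

\end{thebibliography}
}

\end{document}
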